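\documentclass[12pt]{article}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\Hp}{{\mathbb H}}
\newcommand{\Ch}{\widehat{\mathbb C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}

\title{Landing and non-landing hairs at the boundary\\ of exponential Siegel disks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that $E_\kappa(z)=e^z+\kappa$ has a cycle of Siegel disks, of any period, whose rotation number is of bounded type. We prove that the asymptotic value $\kappa$ is accessible from one of the disks and is the landing point of a hair. In particular, infinity is accessible from every disk of the cycle. This settles a conjecture recorded by Rempe \cite{R07}, which was open even for the golden mean. More precisely, we attach to every internal ray of the disk a hair with the same accumulation set. These hairs land for all angles outside a set of zero capacity, and they fail to land for a residual set of angles. By a theorem of Rempe, it follows that the boundary of the cycle contains uncountably many indecomposable continua.
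\end{abstract}

\noindent
{\bf Keywords:} Exponential maps, Siegel disks, accessibility, non-landing hairs, indecomposable continua.

\medskip
\noindent
{\bf Mathematics Subject Classification (2020):} 37F10, 37F20, 37F50.

\section{Introduction}

Let $f$ be a transcendental entire map. We write $I(f)$ for its \emph{escaping set} and $S(f)$ for the closure of its set of critical and asymptotic values, the \emph{singular values}. When $S(f)$ is bounded, $I(f)$ lies in the Julia set and often contains curves to infinity, called \emph{hairs}. They take the place of the external rays of a polynomial. The basic question about a hair is whether it \emph{lands}, that is, whether it has a limit in $\Ch$ at its other end.

For the exponential family
\[
E_\kappa(z)=e^z+\kappa
\]
the answer depends on the asymptotic value $\kappa$. After Devaney \cite{D} found indecomposable continua in this family, non-landing hairs that accumulate on such continua were constructed for certain parameters where $\kappa$ escapes \cite{DJ} or is preperiodic \cite{DJM}. Garijo, Jarque and Moreno Rocha \cite{GJM} obtained them for the maps $a(z-(1-a))e^{z+a}$, $a\ge 3$, which have a non-empty Fatou set. They also studied how such hairs are placed with respect to a Fatou component: the closure of each of their examples meets the boundary of the immediate basin at one point. In all these cases the singular orbit is discrete, and the construction starts from a curve of escaping points that reaches the asymptotic value. Rempe \cite{R07} proved that, for exponential maps, such a curve is enough to produce non-landing hairs. It is known to exist, for example, when $\kappa$ escapes \cite{SZ} or lies in the Julia set and has bounded orbit \cite{BL}.

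In this paper we consider exponential maps with a Siegel disk. Here the singular orbit accumulates on the whole boundary of the disk. If the rotation number is of bounded type, the disk is unbounded \cite{H,GS} and $\kappa$ lies on the boundary of its cycle \cite{R04}. A conjecture recorded in \cite[\S1]{R07} states that $\kappa$ is then \emph{accessible} both from the Siegel disk and from the escaping set, meaning that each of these sets contains a curve converging to $\kappa$. As explained there, this was not known for any rotation number, and we are not aware of later progress. The conjecture matters because the structure theorems for such boundaries assume accessibility of $\kappa$ or of $\infty$ \cite{BD,R07,JF}. For quadratic polynomials the corresponding facts come from a quasiconformal model with a critical circle map \cite{Do,Pe}. Models of this kind have been extended to rational maps \cite{Zh} and to several families of entire maps \cite{Za,YZZ}. They produce quasidisks with a critical point on the boundary, so they cannot describe an exponential Siegel disk.

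We prove the conjecture for every period and every rotation number of bounded type. The steps are as follows. Parametrize the disk $U$ by a map $\varphi$ on the upper half plane that turns the dynamics into a real translation, so that $\ell\mapsto\varphi(t+i\ell)$ is the internal ray of angle $t$. We first show that an internal ray lands at the singular value (Theorem~\ref{thm:inner}). We then associate a hair $\gamma_t$ to each angle $t$ (Proposition~\ref{prop:hairs}), parametrized so that the first return map adds $1$ to the parameter. By pulling back these hairs through a sequence of targets (Theorem~\ref{thm:key}), we show that
\[
\bigl|\gamma_t(-1/\ell)-\varphi(t+i\ell)\bigr|\le C\dist\bigl(\varphi(t+i\ell),\partial U\bigr)
\]
for all $t$ and all $0<\ell\le1$ (Theorem~\ref{thm:follow}). Thus each of these hairs has the same accumulation set as its internal ray, and the conjecture follows (Theorem~\ref{thm:main}). The hair $\gamma_t$ lands for all $t$ outside a set of zero capacity. For a residual set of angles it does not land and, in contrast with \cite{GJM}, its whole accumulation set lies in the boundary of the Fatou component (Theorem~\ref{thm:nonlanding}). Bounded type is used throughout, and we make no claim about other rotation numbers.

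Several tools are borrowed. The cross-ratio argument with a shortest interval is that of Herman and \'Swi\k{a}tek \cite{Sw}. The idea of applying it from outside an invariant subdisk is due to Shishikura (see \cite{Za,Zh}), and Zhang \cite{Zh} controls the cross-ratios by a Schwarz lemma. Proposition~\ref{prop:return} uses a form of Przytycki's shrinking neighborhoods \cite{Pr}. Compensating a bounded loss at each scale by the contraction at the singularity is familiar from complex bounds for critical circle maps \cite{Y}. The word target, and the binary partition, follow \cite{GJM}.

In \S\ref{sec:plane} we study the dynamical plane and prove accessibility from the disk. The main estimate for hairs is in \S\ref{sec:targets}, and its consequences are drawn in \S\ref{sec:geometry}.

\medskip
\noindent
\emph{Notation and terminology.}

$D(x,r)$ is the open disk of center $x$ and radius $r$, and $\Hp$ is the upper half plane. Angles are taken modulo $1$, and $\|t\|=\dist(t,\Z)$. A number is \emph{dyadic} if it has the form $2^{-n}$.

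The letters $c,C$ denote positive constants that may change from line to line. They may depend on the map and on auxiliary constants already fixed, but not on the level $\ell$, the angle or the number of iterates. We write $x\asymp y$ for $cy\le x\le Cy$.

If $\theta$ is of \emph{bounded type}, there is an integer $b$ with the following two properties. First, $\|k\theta\|\ge 1/(bk)$ for $k\ge1$. Second, any $N$ consecutive points of an orbit of $t\mapsto t+\theta$ meet every interval of length $b/N$. By the first property, if $|J|\le C/n$ then the intervals $J-k\theta$, $0\le k\le n$, have bounded overlap modulo $1$. We set $B=b+1$.

We use Beurling's estimate \cite[\S III.9]{GM} in this form. If $\Omega\subsetneq\C$ is simply connected and $A\subset\partial\Omega$ is closed, then the harmonic measure of $A$ at $z\in\Omega$ is at most
\begin{equation}\label{eq:beurling}
C\left(\frac{\min\{\diam A,\ \dist(z,\partial\Omega)\}}{\dist(z,A)}\right)^{1/2},
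\end{equation}
with an absolute constant $C$.

\section{Dynamical plane for Siegel parameters}\label{sec:plane}

From now on $E=E_\kappa$ has a cycle of Siegel disks of period $p$, with rotation number $\theta$ of bounded type. Set $f=E^p$, so that $S(f)=\{\kappa,E(\kappa),\dots,E^{p-1}(\kappa)\}$. The closure of the orbit of $\kappa$ contains the boundaries of the disks \cite[Theorem 7]{Be}. Hence $\kappa$ is neither escaping nor preperiodic.

We need two known facts.

\begin{Theorem}[\cite{GS,R04,R06,BF}]\label{thm:known}
The point $\kappa$ lies on the boundary of a disk of the cycle. Any two disks of the cycle are separated by a pair of periodic hairs that land at a common periodic point.
\end{Theorem}

Indeed, a bounded Siegel disk of bounded type has a critical point on its boundary \cite{GS}, so our disks are unbounded. An unbounded exponential Siegel disk has $\kappa$ on the boundary of its cycle \cite{R04}. Since $\kappa$ does not escape, all periodic hairs land \cite{R06}, and then any two periodic Fatou components are separated by a periodic pair \cite[Corollary D]{BF}.

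Let $U$ be a disk of the cycle with $\kappa\in\partial E(U)$, and let $z_0$ be its center. Set $v=E^{p-1}(\kappa)$ and $v_j=f^j(v)$. These are distinct non-escaping points of $\partial U$. When $p=1$ we have $v=\kappa$, and the next lemma holds with $W=\C$.

\begin{Lemma}\label{lem:W}
There is a simply connected domain $W\supset U$ with the following properties.
\begin{enumerate}
\item[(a)] $\partial W$ is a finite union of periodic hairs and their landing points. Each of its points has arbitrarily small neighborhoods that meet $W$ in a connected set.
\item[(b)] Every $v_j$ lies in $W$, and $S(f)\cap\overline W=\{v\}$.
\item[(c)] A connected set that meets $W$ and is mapped by $f$ into $W$ lies in $W$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Choose a separating pair for every two disks. Let $\Gamma$ be the union of the forward orbits of these pairs under $E$, with their landing points, and let $W$ be the component of $\C\setminus\Gamma$ containing $U$. The set $\Gamma\cup\{\infty\}$ is a finite connected graph, and each finite vertex is joined to $\infty$ by at least two edges. So $W$ is simply connected and (a) holds. The orbit of $\kappa$ avoids $\Gamma$, so $E^j(\kappa)$ lies in the same component of $\C\setminus\Gamma$ as $E^{j+1}(U)$. This gives (b). Statement (c) follows from $f(\Gamma)\subset\Gamma$.
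\end{proof}

Let $\Phi:\D\to U$ be conformal with $\Phi(0)=z_0$. For $w\in\Hp$ set
\[
\varphi(w)=\Phi(e^{2\pi iw}),\qquad \rho(w)=\dist(\varphi(w),\partial U).
\]
Then $f(\varphi(w))=\varphi(w+\theta)$. The \emph{internal ray} of angle $t$ and the closed invariant disk of \emph{level} $\ell>0$ are
\[
\beta_t=\{z_0\}\cup\{\varphi(t+iy):y>0\},\qquad K_\ell=\{z_0\}\cup\{\varphi(w):\im w\ge\ell\}.
\]
Set $d_\ell=\dist(v,K_\ell)$. This decreases to $0$ with $\ell$.

We will often use the following consequences of Koebe's theorem, valid for imaginary parts at most $1$. We have $\rho(w)\asymp \im w\,|\varphi'(w)|$. If $w,w'$ are at bounded hyperbolic distance and $x\in\C\setminus U$, then
\begin{equation}\label{eq:koebe}
\rho(w)\asymp\rho(w'),\quad |\varphi(w)-\varphi(w')|\le C\rho(w),\quad |\varphi(w)-x|\asymp|\varphi(w')-x|.
\end{equation}

\subsection{Dynamics near the invariant curves}

This subsection applies to any entire map $f$ with bounded $S(f)$ and an invariant Siegel disk $U$ of bounded type, provided that $S(f)\cap\partial U$ is a single point $v$, isolated in $S(f)$.

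Fix $\ell_0<1/4$ with $S(f)\cap U\subset K_{\ell_0}$, and assume $\ell\le\ell_0$. Let $\Omega_\ell=\Ch\setminus K_\ell$. For an interval $J$ of length less than $1$, let $\omega_\ell(z,J)$ be the harmonic measure at $z$ of the arc $\varphi(J+i\ell)$ in $\Omega_\ell$. Set
\[
\eta_\ell(J)=\sup_{z\in S(f)\setminus U}\omega_\ell(z,J),\qquad m(z,\ell)=\sup_{|I|=\ell}\omega_\ell(z,I).
\]
The set $S'=S(f)\setminus\overline U$ is compact. By Harnack's inequality there is a finite set $S''\subset S'\cup\{v\}$, independent of $\ell$, such that
\begin{equation}\label{eq:finite}
\eta_\ell(J)\le3\sum_{z\in S''}\omega_\ell(z,J).
\end{equation}

Compose the exterior Riemann map of $K_\ell$ with $\zeta\mapsto e^{2\pi i\bar\zeta}$. This gives an anticonformal universal covering $P:\Hp\to\C\setminus K_\ell$. There is an increasing homeomorphism $h$ of $\R$, commuting with $t\mapsto t+1$, such that $P(h(t))=\varphi(t+i\ell)$. The number $\omega_\ell(P(\zeta),J)$ is the sum of the harmonic measures of $h(J)$ in $\Hp$ at the points $\zeta+n$, $n\in\Z$. If $I$ is compactly contained in $J$ and $I^\pm$ are the components of $J\setminus I$, define
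\[
\Lambda(I,J)=\log\left(1+\frac{|h(I)|\,|h(J)|}{|h(I^-)|\,|h(I^+)|}\right).
\]
If $h(J)=(x_1,x_2)$, this is the length of $h(I)$ in the coordinate $\log\frac{\zeta-x_1}{x_2-\zeta}$. It increases with $I$ and decreases with $J$.

\begin{Lemma}\label{lem:cross}
$(1-\eta_\ell(J))\,\Lambda(I-\theta,J-\theta)\le\Lambda(I,J)$.
\end{Lemma}

\begin{proof}
We may assume $\eta=\eta_\ell(J)<1$. Let $D\subset\Hp$ be the set where the harmonic measure of $h(J)$ exceeds $\eta$. In the coordinate above, $D$ is the strip $0<\im<\pi(1-\eta)$. The set $P(D)$ contains no singular value. So $(f|_U)^{-1}\circ P$, which is defined near $h(J)$, continues to all of $D$. It omits $K_\ell$, because $K_\ell$ is invariant. Therefore it equals $P\circ F$, where $F:D\to\Hp$ is holomorphic and $F(h(t))=h(t-\theta)$ for $t\in J$.

Use the analogous coordinate for $h(J-\theta)$ in the range. After reflection, $F$ maps the strip $|\im|<\pi(1-\eta)$ into the strip $|\im|<\pi$ and preserves the real line. By the Schwarz lemma its derivative on that line is at most $1/(1-\eta)$.
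\end{proof}

\begin{Lemma}\label{lem:holder}
For every $\eps>0$ there are $C,\mu>0$ with the following property. If $s<1$ and $\eta_\ell(J)\le1-\eps$ whenever $|J|\le s$, then $\eta_\ell(I)\le C(|I|/s)^\mu$ whenever $|I|\le s$.
\end{Lemma}

\begin{proof}
Let $|I|\le s/7$, and let $J$ be the concentric interval of length $7|I|$. Among all intervals of length $2|I|$ choose $I_0$ with $|h(I_0)|$ minimal. If $J_0$ is concentric with $I_0$ and three times as long, then $\Lambda(I_0,J_0)\le\log4$.

There is $0\le n\le C/|I|$ with $I\subset I_0-n\theta$, and then $J_0-n\theta\subset J$. Bounded overlap and \eqref{eq:finite} give $\sum_{k<n}\eta_\ell(J_0-k\theta)\le C$. Since $(1-x)^{-1}\le e^{x/\eps}$ for $0\le x\le1-\eps$, Lemma~\ref{lem:cross} gives $\Lambda(I,J)\le C$.

Let $z\in S(f)\setminus U$, and let $\omega$ be harmonic measure in $\Hp$ at a point of $P^{-1}(z)$. By M\"obius invariance of the cross-ratio,
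\[
\frac{\sin\pi\omega(h(I))\ \sin\pi\omega(h(J))}{\sin\pi\omega(h(I^-))\ \sin\pi\omega(h(I^+))}\le C.
\]
All four measures are at most $1-\eps$, so each is comparable with its sine. As $I^+\subset J$, we get $\omega(h(I))\le C\omega(h(I^-))$. Summing over $P^{-1}(z)$ gives $\omega_\ell(z,I)\le C\omega_\ell(z,I^-)$, and hence
\[
\omega_\ell(z,I)\le\frac{C}{C+1}\,\omega_\ell(z,J).
\]
The lemma follows by iterating this inequality.
\end{proof}

The next lemma says that the harmonic measure changes little from one level to the next, unless it is concentrated.

\begin{Lemma}\label{lem:motion}
Let $z\notin U$ and $m=m(z,\ell)$, and let $\Psi:\Omega_\ell\to\D$ be conformal with $\Psi(z)=0$. Then $\Psi(\Omega_{\ell/2})\supset\{|\zeta|<1-Cm\}$, and for every interval $J$,
\[
\omega_{\ell/2}(z,J)\le\omega_\ell(z,J)+C\sqrt m.
\]
\end{Lemma}

\begin{proof}
The map $k=\Psi\circ\varphi$ has no zeros in $0<\im w\le\ell$, and has modulus $1$ on $\im w=\ell$. By reflection it is univalent on each disk $D(t+i\ell,\ell)$. The length of $k([t,t+\ell/2]+i\ell)$ is at most $2\pi m$. Koebe's theorem therefore gives
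\[
|k(t+i\ell/2)-k(t+i\ell)|\le Cm\qquad\text{for all }t,
\]
which proves the first statement. Extend the arc $k(J+i\ell)$ by $\sqrt m$ at both ends. The harmonic measure of the extended arc in $\D$ is at least $1-C\sqrt m$ at each point of $k(J+i\ell/2)$. The maximum principle in $\Psi(\Omega_{\ell/2})$ gives the second statement.
\end{proof}

\begin{Theorem}\label{thm:inner}
After composing $\Phi$ with a rotation, the internal ray $\beta_0$ lands at $v$. Moreover, the following statements hold.
\begin{enumerate}
\item[(a)] $|\varphi(i\ell)-v|\asymp\rho(i\ell)\asymp d_\ell$ for $0<\ell\le1$.
\item[(b)] There is $\mu>0$ with $c(y/\ell)^{1/\mu}\le d_y/d_\ell\le C(y/\ell)^\mu$ for $0<y\le\ell\le1$.
\item[(c)] For every $\eps>0$ there is $M$ such that $\omega_\ell(v,[-M\ell,M\ell])>1-\eps$ for all sufficiently small dyadic $\ell$.
\end{enumerate}
\end{Theorem}

\begin{proof}
In the coordinate $1/(z-z_0)$ the domains $\Omega_\ell$ are uniformly bounded. We use this coordinate for conformal radii and for \eqref{eq:beurling}. In it, the arcs $\varphi([t,t+\ell]+i\ell)$ have diameters tending to $0$ uniformly in $t$. This follows from Koebe's theorem, since the area of $U\setminus K_{2\ell}$ tends to $0$. Hence \eqref{eq:beurling} gives
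\begin{equation}\label{eq:others}
\sup_{z\in S'}m(z,\ell)\to0\qquad\text{as }\ell\to0.
\end{equation}

We first show that $m(v,\ell)$ is bounded below. Let $L$ be a large integer and $\delta=1/(4L)$. Suppose that for some $\ell\le\min\{\ell_0,\delta\}$ we have $m(z,\ell)\le\delta$ for all $z\in S(f)\setminus U$. Put $s=L\ell$ and $y_n=2^{-n}\ell$. Then $\eta_\ell(J)\le1/4$ for $|J|\le s$. We claim that $\eta_{y_n}(J)\le1/2$ for all such $J$ and all $n$. If this holds for the indices $k\le n$, Lemma~\ref{lem:holder} with $\eps=1/2$ gives
\[
m(z,y_k)\le C(2^kL)^{-\mu},\qquad z\in S(f)\setminus U,\quad k\le n.
\]
By Lemma~\ref{lem:motion}, $\eta_{y_{n+1}}(J)\le1/4+C\sum_{k\ge0}(2^kL)^{-\mu/2}$. This is at most $1/2$ if $L$ was chosen large enough, which proves the claim. In particular $\sum_n m(v,y_n)<\infty$. By the first statement of Lemma~\ref{lem:motion}, the conformal radii of the $\Omega_{y_n}$ at $v$ are bounded below. This contradicts $v\in\partial U$.

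In view of \eqref{eq:others}, for each small $\ell$ there is thus an interval $I_\ell=[t_\ell,t_\ell+\ell]$ with
\begin{equation}\label{eq:atom}
\omega_\ell(v,I_\ell)>\delta.
\end{equation}

Next we compare different levels. Given $0<\eps<1/2$, choose $M\ge1$ with $CM^{-\mu}<\delta$, where $C,\mu$ are the constants of Lemma~\ref{lem:holder}. By \eqref{eq:atom}, the hypothesis of that lemma fails for $s=M\ell$. By \eqref{eq:others}, if $\ell$ is small, there is therefore an interval $J_\ell$ with
\[
|J_\ell|\le M\ell,\qquad \omega_\ell(v,J_\ell)>1-\eps.
\]
Comparison with harmonic measure in the strip $0<\im w<\ell$ shows that $\omega_\ell(\cdot,[t,t+\ell])\ge c_0$ on $\varphi([t,t+\ell/2]+i\ell/2)$, for an absolute $c_0\in(0,1)$. By the maximum principle,
\[
\omega_\ell(v,[t_{\ell/2},t_{\ell/2}+\ell])\ge c_0\,\omega_{\ell/2}(v,I_{\ell/2})>c_0\delta.
\]
If $\eps<c_0\delta$, then $J_\ell$ meets both this interval and $I_\ell$ modulo $1$. So $\|t_\ell-t_{\ell/2}\|\le C\ell$. The angles $t_\ell$ converge along dyadic levels, and we rotate $\Phi$ so that the limit is $0$. Then $\|t_\ell\|\le C\ell$ for dyadic $\ell$, and (c) follows.

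Let $A=\varphi(I_\ell+i\ell)$. By \eqref{eq:beurling} and \eqref{eq:atom},
\[
\dist(v,A)\le C\min\{\diam A,\ d_\ell\}.
\]
This also holds in the original coordinate, because $A$ lies in a small neighborhood of $v$. On the other hand $d_\ell\le\dist(v,A)$, and $\diam A\asymp\rho(t_\ell+i\ell)\le C\dist(v,A)$. So all these quantities are comparable. Now \eqref{eq:koebe} gives (a) for small dyadic $\ell$, and then for all $\ell\le1$, since $d_\ell$ is monotone. In particular $\beta_0$ lands at $v$.

The lower bound in (b) follows from (a) and \eqref{eq:koebe}. For the upper bound, note that the disks $D(\varphi(i2^{-j}\ell),c\,d_{2^{-j}\ell})$, $j\ge0$, are disjoint if $c$ is small, and they lie in $D(v,Cd_\ell)$. Comparing areas, we get $d_{2^{-j}\ell}\le d_\ell/2$ for some $j$ independent of $\ell$.
\end{proof}

We keep this normalization of $\Phi$. For $j\ge0$ the ray $\beta_{j\theta}$ lands at $v_j$. We write $\overline\beta_{j\theta}=\beta_{j\theta}\cup\{v_j\}$ and $\varphi(j\theta)=v_j$.

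\subsection{Dynamics near $z=v$}

\begin{Proposition}\label{prop:return}
There is $c>0$ such that for each small $\ell$ some iterate $f^k$, with $k\ge c/\ell$, maps $D(v,c\,d_\ell)$ univalently into $D(v,d_\ell)$.
\end{Proposition}

\begin{proof}
We may assume that $\ell$ is dyadic and $D(v,d_\ell)\subset W$. Let $\nu>0$ be a small constant, to be fixed below. We first find $w$, at hyperbolic distance at most $C(\nu)$ from $i\ell$, such that $a=\varphi(w)$ and $r_0=|a-v|$ satisfy
\[
\im w\le\ell/2,\qquad r_0\le d_\ell/2,\qquad \rho(w)\le\nu r_0.
\]
Consider the hyperbolic disk of radius $L$ about $iy$, where $y$ is small. The function $\log(\varphi-v)$ is univalent there. Its derivative with respect to the hyperbolic metric is comparable to $\rho/|\varphi-v|\le1$. So the image has area at most $CL^2$, whereas the disk has hyperbolic area at least $ce^L$. If $L=L(\nu)$ is large, the disk therefore contains a point $w$ with $\rho(w)\le\nu|\varphi(w)-v|$. By Theorem~\ref{thm:inner}, the other two conditions hold if $y$ is a small fixed multiple of $\ell$.

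Define radii $r_k$ and branches $L_k$ of $f^{-k}$ on $D_k=D(a,r_k)$, with $L_k(a)=\varphi(w-k\theta)$, by induction. Let $L_0$ be the identity, and let $r_{k+1}$ be the largest $r\le r_k$ such that $L_k$ omits $v$ on $D(a,r)$. By Lemma~\ref{lem:W}, the branch $L_{k+1}$ exists on $D_{k+1}$, and all these branches take values in $W\setminus K_\ell$. Note that $r_1=r_0$ and $r_k\ge\rho(w)$.

Choose $0\le n\le C/\im w$ with $\|\re w-n\theta\|\le\im w$. With constants independent of $\nu$ we have
\[
|L_n(a)-v|\le C\rho(w-n\theta),\qquad |L_n'(a)|\asymp\rho(w-n\theta)/\rho(w).
\]
As $L_n$ omits $v$ on $D_{n+1}$, the one-quarter theorem gives $r_{n+1}\le C\rho(w)\le C\nu r_0$. Fix $\nu$ so that this is at most $r_0/2$. Then $n\le C/\ell$ and
\begin{equation}\label{eq:shrink}
\sum_{k=1}^n\left(1-\frac{r_{k+1}}{r_k}\right)\ge\frac12.
\end{equation}

Let $I_k=[-\ell,\ell]-k\theta$. The positive harmonic function $\omega_\ell(L_k(\cdot),I_k)$ on $D_k$ is at least $c$ at $a$, by comparison with the strip $0<\im<\ell$. If $r_{k+1}<r_k$, then $L_k$ takes the value $v$ on $\partial D_{k+1}$. Harnack's inequality gives
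\[
1-\frac{r_{k+1}}{r_k}\le C\omega_\ell(v,I_k).
\]
By bounded overlap and Theorem~\ref{thm:inner}(c), there is $M$ such that the terms with $\|k\theta\|>M\ell$ contribute at most $1/4$ to \eqref{eq:shrink}. The number of remaining terms is bounded. So there is $k\ge1$ with $\|k\theta\|\le M\ell$ and $r_{k+1}\le(1-c)r_k$.

For this $k$ we have $k\ge1/(bM\ell)$ and, by \eqref{eq:koebe}, $|L_k'(a)|\asymp1$. Also $r_k\ge\rho(w)\ge c\,d_\ell$. By Koebe's theorem, $L_k(D_k)$ contains $D(v,c\,d_\ell)$. Since $D_k\subset D(v,d_\ell)$, the proposition follows.
\end{proof}

\begin{Corollary}\label{cor:forward}
The following statements hold for $0<\ell\le1$.
\begin{enumerate}
\item[(a)] For each $R\ge1$ there is $c_R\in(0,1)$ such that $f^j$ is univalent on $D(v,Rd_\ell)$ for $0\le j\le c_R/\ell$.
\item[(b)] If $0\le j\le B/\ell$, then $|\varphi(j\theta+i\ell)-v_j|\asymp\rho(j\theta+i\ell)\asymp|(f^j)'(v)|\,d_\ell$.
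\end{enumerate}
\end{Corollary}

\begin{proof}
For (a), apply the proposition at a large fixed multiple of $\ell$ and use Theorem~\ref{thm:inner}(b). For the levels where this multiple is not small, a small $c_R$ allows only $j=0$.

For (b), fix $R$ with $|\varphi(iy)-v|<Rd_y/2$ for all $y\le1$. At the level $y=c_R\ell/B$ the estimate follows from (a), Theorem~\ref{thm:inner}(a) and Koebe's theorem. It passes to the level $\ell$ by \eqref{eq:koebe}.
\end{proof}

We can now show that distant parts of an invariant curve stay away from the singular orbit.

\begin{Lemma}\label{lem:separation}
For every $R$ there is $M\ge1$ with the following property. If $0<\ell\le1$, $0\le j\le1/(M\ell)$ and
\[
|\varphi(t+i\ell)-\varphi(j\theta+i\ell)|\le R\,\rho(j\theta+i\ell),
\]
then $\|t-j\theta\|\le M\ell$.
\end{Lemma}

\begin{proof}
Let $R'$ be large in terms of $R$, and assume $j\le c_{R'}/(2\ell)$. By Corollary~\ref{cor:forward} and the one-quarter theorem, the disk $D(v,R'd_\ell/2)$ contains $\varphi(i\ell)$ and a point $x$ with $f^j(x)=\varphi(t+i\ell)$. For $0\le k\le c_{R'}/(2\ell)$ the same corollary and Koebe's theorem give
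\[
|f^{j+k}(x)-f^{j+k}(\varphi(i\ell))|\le C\rho((j+k)\theta+i\ell).
\]
Put $\Delta=t-j\theta$. We have shown that
\begin{equation}\label{eq:shift}
|\varphi(w+\Delta)-\varphi(w)|\le C\rho(w)
\end{equation}
on a $C\ell$-dense subset of the line $\im w=\ell$. At these points also $\rho(w+\Delta)\le C\rho(w)$. So by \eqref{eq:koebe}, inequality \eqref{eq:shift} holds on the whole line. Hence the holomorphic function
\[
z\mapsto\frac{\Phi(e^{2\pi i\Delta}z)-\Phi(z)}{z\,\Phi'(z)},\qquad z\in\D,
\]
is bounded by $C\ell$ on the circle $|z|=e^{-2\pi\ell}$. Its value at $0$ is $e^{2\pi i\Delta}-1$. The maximum principle gives $\|\Delta\|\le C\ell$.
\end{proof}

\begin{Lemma}\label{lem:proper}
For every $R\ge1$ there is $M$ such that the following holds for all small $\ell$. Suppose that $\im w\ge\ell$, or that $w=j\theta+iy$ with $y\ge0$ and $0\le j\le B/\ell$. If $|\varphi(w)-v|\le Rd_\ell$, then $\dist(w,\Z)\le M\ell$.
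\end{Lemma}

\begin{proof}
Let $y=\im w$, and suppose first that $y\ge\ell$. Then $d_y\le Rd_\ell$, so $y\le C\ell$ by Theorem~\ref{thm:inner}(b). Also $|\varphi(w)-\varphi(iy)|\le C\rho(iy)$, and Lemma~\ref{lem:separation} applies with $j=0$.

Now let $w=j\theta+iy$. Let $M_0$ be given by Lemma~\ref{lem:separation} for a constant $R_0$ specified below, and put $\ell'=\ell/(BM_0)$ and $w'=j\theta+i\ell'$. If $y\ge\ell'$, use the first case at the level $\ell'$. If $y<\ell'$, Corollary~\ref{cor:forward}(b) gives $|\varphi(w)-\varphi(w')|\le C\rho(w')$. When $\rho(w')\le Rd_\ell$, the first case applies to $w'$. When $\rho(w')>Rd_\ell$, we have
\[
|\varphi(i\ell')-\varphi(w')|\le Cd_\ell+Rd_\ell+C\rho(w')\le R_0\,\rho(w'),
\]
where $R_0$ depends on neither $R$ nor $M_0$. Lemma~\ref{lem:separation} then gives $\|j\theta\|\le M_0\ell'$.
\end{proof}

\subsection{Dynamics near infinity}

The branch of $E^{-(p-1)}$ from $U$ to $E(U)$ extends to $W$. It sends $v$ to $\kappa$, because $\kappa\in\partial E(U)$. Hence $E(\beta_{-\theta})$ lands at $\kappa$. It follows that the real part tends to $-\infty$ along $\beta_{-\theta}$ and to $+\infty$ along $\beta_{-2\theta}$. Real parts are bounded below on $\partial W$, so $W$ contains a left half plane. Finally, $f(z)=E^{p-1}(\kappa+e^z)$, so far to the left we have
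\begin{equation}\label{eq:left}
|f(z)-v|\asymp|f'(z)|\asymp e^{\re z}.
\end{equation}

Divide $\R/\Z$ into the positively oriented arcs $A_0=[-2\theta,-\theta)$ and $A_1=[-\theta,-2\theta)$. Define $e(t)\in\{0,1\}$ by $t\in A_{e(t)}$. The domain
\[
W_*=W\setminus(\overline\beta_0\cup\beta_{-\theta})
\]
is simply connected and contains no singular value. For $i=0,1$, let $G_i$ be the branch of $f^{-1}$ on $W_*$ that agrees with $(f|_U)^{-1}$ at the angles interior to $A_i+\theta$. Set $T_i=G_i(W_*)\subset W$. The domains $T_0$ and $T_1$ avoid the curve $\beta_{-\theta}\cup\beta_{-2\theta}$ and lie on different sides of it. In particular, the angle of any point of $T_i\cap U$ belongs to $A_i$.

We recall the description of hairs with bounded address; see \cite{SZ} and \cite[\S\S2--3]{R07}.

\begin{Theorem}[Schleicher and Zimmer, 2003]
Suppose that $\kappa$ does not escape. To each bounded sequence $s=(s_0,s_1,\dots)$ of integers corresponds an injective curve $g_s:(0,\infty)\to I(E)$, the hair of address $s$. These curves are pairwise disjoint, and
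\[
E(g_s(x))=g_{\sigma s}(e^x-1),\qquad g_s(x)=x+2\pi is_0+o(1)\ \text{ as }x\to\infty,
\]
where $\sigma$ is the shift. Adding $1$ to $s_0$ translates $g_s$ by $2\pi i$. On each set of addresses with a common bound, the error term is uniform and $g_s(x)$ is continuous in $(s,x)$.
\end{Theorem}

We change the parameter, in the same way for all hairs, so that it runs over $\R$ and $f(g_s(\tau))=g_{\sigma^ps}(\tau+1)$.

\begin{Proposition}\label{prop:hairs}
There are hairs $\gamma_t=g_{s(t)}$, $t\in\R/\Z$, with uniformly bounded addresses, such that $\gamma_t\subset T_{e(t)}$ and
\[
\gamma_t(\tau)=G_{e(t)}\bigl(\gamma_{t+\theta}(\tau+1)\bigr).
\]
When $\tau$ is restricted to a bounded interval, all the points $\gamma_t(\tau)$ lie in a compact subset of $W\cap I(f)$.
\end{Proposition}

\begin{proof}
By Lemma~\ref{lem:W}, $G_i$ extends continuously to $X=\overline W\setminus(\overline\beta_0\cup\beta_{-\theta})$. It sends each hair in $\overline W$ to a hair in $\overline W$, and places $p$ new entries in front of the address.

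These entries have a common bound. Indeed, for $0\le j<p$ the map $E$ is injective on the path connected set $E^j(G_i(X))$. Suppose that this set contains two hairs whose first entries differ by at least $2$. Then it contains a simple curve that tends to infinity along both. The translate of this curve by $2\pi i$ has one end on each side of the curve. So the two curves meet, which contradicts injectivity.

Thus, for a large bound $Q$, both $G_0$ and $G_1$ act on
\[
\Sigma=\{s:\ g_s\subset\overline W,\ |s_k|\le Q\text{ for all }k\}.
\]
This set is compact, and it is non-empty because either $W=\C$ or $\partial W$ contains a periodic hair. The action is continuous, since $s\mapsto g_s(0)$ is an embedding of $\Sigma$. Any finitely many of the equations $s(t)=G_{e(t)}\,s(t+\theta)$ have a solution in $\Sigma$, as $\theta$ is irrational. By compactness there is a solution of all of them.

It remains to show that the closure of $\{s(t)\}$ contains no address of a hair in $\partial W$. Suppose that $s(t_n)\to r$ and $t_n\to t$, where $g_r$ is invariant under $f^q$. Then $s(t_n+kq\theta)\to r$ for every $k\ge0$. For each $i$ we can choose $k$ so that $t+kq\theta$ is interior to $A_i$. Hence $g_r\subset\overline{T_0}\cap\overline{T_1}\subset\beta_{-\theta}\cup\beta_{-2\theta}\subset U$, which is impossible.
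\end{proof}

\begin{Lemma}\label{lem:speed}
If $\ell$ is small, $0\le j\le B/\ell$ and $\tau\ge-B/\ell$, then for every $t$,
\[
|\gamma_t(\tau)-v_j|\ge c\,\rho(j\theta+i\ell).
\]
\end{Lemma}

\begin{proof}
The set $H=\{g_s(\tau):s\in\Sigma,\ \tau\ge0\}$ is closed and does not contain $v$. Apply Proposition~\ref{prop:return} at a small fixed multiple of $\ell$. We obtain $k\ge2B/\ell$ and a disk $D=D(v,c\,d_\ell)$ on which $f^k$ is univalent and omits $H$. Since $f^{k-j}(\gamma_t(\tau))\in H$, we have $\gamma_t(\tau)\notin f^j(D)$. Now use the one-quarter theorem and Corollary~\ref{cor:forward}(b).
\end{proof}

\section{Targets in the left half plane}\label{sec:targets}

We will measure the distance from a point of a hair to its internal ray by the harmonic measure of a short arc of $\partial K_\ell$. The main result of this section, Theorem~\ref{thm:key}, shows that this measure stays bounded below when we pull back and pass from one level to the next. The passage is made when the angle is close to $-\theta$, so the arc lies far to the left.

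\begin{Definition}
A \emph{target} is a triple $(\ell,N,t)$, where $\ell$ is small and dyadic, $N$ is an integer with $1/\ell\le N\le B/\ell$, and $\|t+\theta\|\le\ell$. Its \emph{domain} is
\[
Z=W\setminus\Bigl(K_\ell\cup\beta_{-2\theta}\cup\bigcup_{j=0}^{N-1}\overline\beta_{j\theta}\Bigr).
\]
Let $J=[t^-,t^+)$ be the interval that contains $t$ and is bounded by two neighboring points of $\{0,\theta,\dots,(N-1)\theta\}$. The \emph{base} of the target is the arc $\varphi(\overline J+i\ell)$, and its \emph{sector} is $\varphi((t^-,t^+)+i(0,\ell))$. We denote by $u$ the harmonic measure of the base in $Z$.
\end{Definition}

The set $Z$ is a simply connected domain that contains $W\cap I(f)$. Since $\theta$ is of bounded type, $|J|\asymp\ell$. We take $\ell$ so small that $-2\theta\notin\overline J$. Then the sector lies in $Z$.

\begin{Lemma}\label{lem:branches}
Let $(\ell,N,t)$ be a target. For $0\le k\le N$ there is a branch $L_k:Z\to W$ of $f^{-k}$ that agrees with $(f|_U)^{-k}$ on the sector. Moreover:
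\begin{enumerate}
\item[(a)] $L_k(\gamma_t(\tau))=\gamma_{t-k\theta}(\tau-k)$ for all $\tau$.
\item[(b)] The angle of every point of $L_N(Z)\cap U$ is within $C\ell$ of $t-N\theta$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The branch $L_1$ exists on the simply connected domain $W\setminus(\overline\beta_0\cup\beta_{-2\theta})$. The curve $\beta_{-\theta}\cup\beta_{-2\theta}$ divides $W$ into two domains, and the slit $\overline\beta_0$ disconnects neither of them. Since $\gamma_t\subset T_{e(t)}$, the hair $\gamma_t$ lies in the same component of $W_*\setminus\beta_{-2\theta}$ as the points of $U$ with angle slightly larger than $t$. On this component $L_1=G_{e(t-\theta)}$. This proves (a) for $k=1$.

Let $1\le k<N$. The map $f^k$ sends $\overline\beta_0\cup\beta_{-\theta}$ into $\overline\beta_{k\theta}\cup\overline\beta_{(k-1)\theta}$, which is disjoint from $Z$. So $L_k(Z)\subset W_*$, and we may set
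\[
L_{k+1}=G_{e(t-(k+1)\theta)}\circ L_k.
\]
This is the required branch on the sector, and (a) follows by induction.

Let $t_1$ be the angle of a point of $L_N(Z)\cap U$, and let $t_2=t-N\theta$. The last formula shows that $e(t_1+k\theta)=e(t_2+k\theta)$ for $0\le k\le N-2$. The set of $x$ with $e(x)\ne e(x+t_2-t_1)$ contains an interval of length $\min\{\|t_2-t_1\|,\|\theta\|\}$. This interval is missed by $N-1$ consecutive points of an orbit, so its length is at most $b/(N-1)$. This proves (b).
\end{proof}

Next we describe the targets of deep level. We use the following form of Carath\'eodory's theorem \cite[Corollary 2.4]{Po}. Suppose that simply connected domains omit a fixed disk and converge to their kernel, and that their complements in $\Ch$ are uniformly locally connected. Then their normalized Riemann maps converge uniformly up to the boundary, in the spherical metric.

\begin{Lemma}\label{lem:limit}
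Let $(\ell_n,N_n,t_n)$ be targets with domains $Z_n$ and with $\ell_n\to0$. Set
\[
a_n=\varphi(-\theta+i\ell_n/2),\qquad \psi_n(w)=\varphi(-\theta+\ell_nw)-a_n,
\]
and let $\Xi_n=\{((j+1)\theta+m)/\ell_n:\ 0\le j<N_n,\ m\in\Z\}$. After passing to a subsequence, the following statements hold.
\begin{enumerate}
\item[(a)] The maps $\psi_n$ converge to a univalent map $\psi$ on $\Hp$, and the sets $\Xi_n$ converge locally to a discrete set $\Xi\subset\R\setminus\{0\}$. The map $\psi$ extends continuously and injectively to
\[
\mathcal C=\{\im w\ge1\}\cup(\Xi+i[0,1]).
\]
If $x_n\in\Xi_n$ and $x_n\to x$, then $\psi_n(x_n+iy)\to\psi(x+iy)$ uniformly for $0\le y\le1$.
\item[(b)] $Z_\infty=\C\setminus\psi(\mathcal C)$ is a simply connected domain that contains a left half plane.
\item[(c)] There are conformal maps $\Pi_n:\Hp\to Z_n-a_n$ and $\Pi:\Hp\to Z_\infty$, continuous on $\overline\Hp\cup\{\infty\}$, such that $\Pi_n\to\Pi$ uniformly in the spherical metric and $\Pi^{-1}(\infty)=\{\infty\}$.
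\item[(d)] $\dist(\Pi(\zeta),\partial Z_\infty)\to\infty$ as $\zeta\to\infty$ with $\eps\le\arg\zeta\le\pi-\eps$, for every $\eps>0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By \eqref{eq:left} and Theorem~\ref{thm:inner}(a), we have $e^{\re a_n}\asymp d_{\ell_n}$ and $|\psi_n'(i/2)|\asymp1$. As $\psi_n(i/2)=0$, a subsequence converges to a univalent map $\psi$. The points of $\Xi_n\cup\{0\}$ are at least $1/(bB)$ apart, so we may assume that $\Xi_n$ converges. For $x\in\Xi_n$ and $0<y\le1$, Corollary~\ref{cor:forward}(b) and Theorem~\ref{thm:inner}(b) give
\begin{equation}\label{eq:tips}
|\psi_n(x+iy)-\psi_n(x)|\asymp y|\psi_n'(x+iy)|\le Cy^\mu|\psi_n'(x+i)|.
\end{equation}
This yields the continuous extension and the uniform convergence. Since $\psi$ is univalent, the points $\psi(x)$, $x\in\Xi$, lie outside $\psi(\Hp)$.

Suppose that $\psi(x)=\psi(x')$ with $x,x'\in\Xi$, and fix a small $y$. By \eqref{eq:tips}, after interchanging $x$ and $x'$ if necessary,
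\[
|\psi(x+iy)-\psi(x'+iy)|\le Cy|\psi'(x+iy)|,
\]
with $C$ independent of $y$. For large $n$ the same holds, with $2C$, for $\psi_n$ and the corresponding points of $\Xi_n$. Lemma~\ref{lem:separation} applies at the level $y\ell_n$ once $y\le1/(BM)$, and gives $|x-x'|\le My$. Hence $x=x'$. This proves (a).

Let $Y_n=\Ch\setminus(Z_n-a_n)$. We claim that for every $R$ there is $M$ such that, for large $n$,
\begin{equation}\label{eq:local}
Y_n\cap\{z\in\C:\re z\le R\}\subset\psi_n(\mathcal C_n\cap\{|w|\le M\}),
\end{equation}
where $\mathcal C_n$ is defined like $\mathcal C$, using $\Xi_n$. Real parts are bounded below on $\C\setminus W$ and on $\beta_{-2\theta}$, while $\re a_n\to-\infty$. So these two sets play no role. By \eqref{eq:left}, $f$ maps the half plane $\re(z-a_n)\le R$ into $D(v,Ce^Rd_{\ell_n})$. The claim now follows from Lemma~\ref{lem:proper}.

By \eqref{eq:local}, $\re\psi(w)\to+\infty$ as $w\to\infty$ in $\mathcal C$, and $Y_n$ converges to $Y=\psi(\mathcal C)\cup\{\infty\}$ in the Hausdorff metric. The set $Y$ is a closed Jordan domain with disjoint arcs attached, and these arcs accumulate only at $\infty$. This gives (b), and shows that $Z_n-a_n$ converges to $Z_\infty$ as a kernel with respect to $0$. The boundary of $Z_\infty$ in $\Ch$ is locally connected, and $\infty$ is not a cut point of it. So exactly one boundary point of $\Hp$ is sent to $\infty$ by a Riemann map $\Pi$ \cite[Proposition 2.5]{Po}, and we take this point to be $\infty$.

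For (c) it remains to check that the $Y_n$ are uniformly locally connected. Each $Y_n$ is locally connected. So it suffices to show that two sequences of points of $Y_n$ with a common limit can be joined by continua in $Y_n$ whose diameters tend to $0$. If the limit is finite, this follows from (a) and \eqref{eq:local}. Suppose that the limit is $\infty$. For each $M$, both points eventually lie in the continuum
\[
Y_n\setminus\psi_n(\mathcal C_n\cap\{|\re w|<M,\ \im w<M\}).
\]
By \eqref{eq:local}, this continuum lies in any given neighborhood of $\infty$ if $M$, and then $n$, are large. This proves (c).

By Koebe's theorem it is enough to prove (d) for $\zeta=iR$. Consider the half line $X=(-\infty,-L]\subset Z_\infty$, with $L$ large. The curve $\Pi^{-1}(X)$ tends to $\infty$. For large $R$ it therefore crosses the half annulus $\Hp\cap\{R/2<|\zeta|<2R\}$. There it either contains $iR$ or separates $iR$ from one of the two straight sides. In the second case, the harmonic measure of $X$ in $Z_\infty\setminus X$ at $\Pi(iR)$ is bounded below by an absolute constant. In both cases \eqref{eq:beurling} gives
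\[
\dist(\Pi(iR),X)\le C\dist(\Pi(iR),\partial Z_\infty).
\]
Hence $\dist(X,\partial Z_\infty)\le(C+1)\dist(\Pi(iR),\partial Z_\infty)$ for large $R$. The left side tends to infinity with $L$, which proves (d).
\end{proof}

\begin{Theorem}\label{thm:key}
There are $\ell_*,c_*>0$ with the following property. Let $(2\ell,N,t)$ and $(\ell,N',t')$ be targets with $\ell\le\ell_*$ and $t'=t-N\theta$, and let $u,u'$ be the harmonic measures of their bases. If $\tau-N\ge-B/\ell$, then
\[
u'\bigl(\gamma_{t'}(\tau-N)\bigr)\ge\min\bigl\{c_*,\ u(\gamma_t(\tau))\bigr\}.
\]
\end{Theorem}

\begin{proof}
Let $Z,Z'$ be the two domains, and let $V=L_N(Z)$, with $L_N$ as in Lemma~\ref{lem:branches}. Define $\chi=u\circ f^N$ on $V$ and $\chi=0$ elsewhere. Put $z=\gamma_{t'}(\tau-N)$. By Lemma~\ref{lem:branches}(a), $\chi(z)=u(\gamma_t(\tau))$.

For each $\eps>0$, the set $\{u\ge\eps\}$ approaches the boundary of $Z$ only at the base, and only from within the sector. The pullback of the base by $(f|_U)^{-N}$ lies in $K_{2\ell}$. Hence $\chi$ is continuous on $\Ch\setminus K_{2\ell}$ and subharmonic on $\C\setminus K_{2\ell}$, with $0\le\chi\le1$. Moreover $f$ is injective on $V$ and has period $2\pi i$. Therefore
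\begin{equation}\label{eq:thin}
V\text{ meets each vertical line in a set of length at most }2\pi.
\end{equation}

Suppose that the theorem is false. Then there is a sequence of such data with
\begin{equation}\label{eq:contrary}
\ell_n\to0,\qquad u_n'(z_n)\to0,\qquad u_n'(z_n)<\chi_n(z_n).
\end{equation}
Apply Lemma~\ref{lem:limit} to the targets $(\ell_n,N_n',t_n')$. From now on constants may depend on the sequence, but not on $n$. Let $\hat\chi_n$ and $\hat u_n$ be the compositions of $\chi_n$ and $u_n'$ with $\Pi_n+a_n$.

By Lemma~\ref{lem:branches}(b), the points of $V_n\cap U$ have angles within $C\ell_n$ of $-\theta$. Since $V_n$ is open, the same holds for $j\theta$ whenever $v_j\in V_n$. Also $V_n\subset W$. By Lemma~\ref{lem:limit}(a), the set $V_n\cap\partial Z_n'$ therefore lies within a bounded distance of $a_n$. The same is true of the base of the second target, whose diameter is bounded below.

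By Lemma~\ref{lem:limit}(c) there is then $x_0$ with two properties. The function $\hat\chi_n$ vanishes on $\R\setminus[-x_0,x_0]$, and $\hat u_n$ is the harmonic measure of a subinterval of $[-x_0,x_0]$ of length at least $c$. Consequently,
\begin{equation}\label{eq:first}
\hat\chi_n(\zeta)\le\frac{C}{|\zeta|},\qquad \hat u_n(\zeta)\ge\frac{c\,\im\zeta}{1+|\zeta|^2}\qquad\text{for }\zeta\in\Hp.
\end{equation}

We improve the first bound by using \eqref{eq:thin}. Let $r=\dist(\Pi_n(\zeta)+a_n,\partial Z_n')/10$. By the Schwarz lemma and \eqref{eq:first}, $\chi_n\le C/|\zeta|$ on the disk $D(\Pi_n(\zeta)+a_n,r)$. The set $V_n$ occupies an area of at most $4\pi r$ in this disk. The mean value inequality gives
\[
\hat\chi_n(\zeta)\le\frac{C}{r|\zeta|}.
\]
Fix a small $\eps>0$. By Lemma~\ref{lem:limit}(d) we can choose $R>x_0+1$ so that, for all large $n$,
\[
\hat\chi_n(Re^{i\alpha})\le\eps/R\qquad\text{for }\eps\le\alpha\le\pi-\eps.
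\]
With \eqref{eq:first}, this gives $\int_0^\pi\hat\chi_n(Re^{i\alpha})\,d\alpha\le C\eps/R$. Consider the domain $\Hp\cap\{|\zeta|>R\}$. At a point with $|\zeta|\ge2R$, its harmonic measure on the semicircle has density at most $CR\im\zeta/|\zeta|^2$ with respect to $d\alpha$. Since $\hat\chi_n$ vanishes on the rest of the boundary,
\[
\hat\chi_n(\zeta)\le C\eps\,\frac{\im\zeta}{|\zeta|^2}\qquad\text{for }|\zeta|\ge2R,
\]
where $C$ does not depend on $\eps$ or $R$. For $\eps$ small enough we conclude from \eqref{eq:first} that $\hat\chi_n\le\hat u_n$ when $|\zeta|\ge2R$.

Write $z_n=\Pi_n(\zeta_n)+a_n$. By \eqref{eq:contrary} we must have $|\zeta_n|<2R$, and then $\im\zeta_n\to0$ by \eqref{eq:first}. So a subsequence of $z_n-a_n$ converges to a point of $\psi(\mathcal C)$. This point is not in $\psi(\Hp)$, because $z_n\notin U$. It is therefore $\psi(x)$ for some $x\in\Xi$. This means that there are indices $0\le j_n<N_n'$ with
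\[
|z_n-v_{j_n}|\to0,\qquad \rho(j_n\theta+i\ell_n)\asymp|\psi'(x+i)|>0.
\]
This contradicts Lemma~\ref{lem:speed}.
\end{proof}

\section{Geometry of hairs}\label{sec:geometry}

We now show that each hair $\gamma_t$ follows the internal ray $\beta_t$, and deduce our results on landing. Accumulation sets are taken in $\Ch$, as $\tau\to-\infty$ for a hair and as $\ell\to0$ for an internal ray.

\begin{Theorem}\label{thm:follow}
There is $C$ such that for every angle $t$ and every $0<\ell\le1$,
\[
\bigl|\gamma_t(-1/\ell)-\varphi(t+i\ell)\bigr|\le C\dist\bigl(\varphi(t+i\ell),\partial U\bigr).
\]
The hair $\gamma_t$ and the internal ray $\beta_t$ have the same accumulation set. The same statements hold for the other disks $E^j(U)$, $0<j<p$, with $E^j\circ\gamma_t$ and $E^j\circ\varphi$ in place of $\gamma_t$ and $\varphi$.
\end{Theorem}

\begin{proof}
By compactness we may assume that $\ell$ is small. Let $\tau=-1/\ell$ and $m=\lceil1/\ell\rceil$. Put $\ell_n=2^{-n}$, and fix $n_*$ so that $\ell_{n_*}\le\ell_*$ and targets of this level are defined.

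We choose integers $m_n$, $n\ge n_*$, so that the angles $t_n=t+(m-m_n)\theta$ satisfy $\|t_n+\theta\|\le\ell_n$. Since $\theta$ is of bounded type, this can be done with
\[
0\le m_{n_*}\le B/\ell_{n_*},\qquad N_n=m_{n+1}-m_n\in[1/\ell_n,B/\ell_n].
\]
Then $(\ell_n,N_n,t_n)$ is a target, and $m_n\le B/\ell_n$ by induction. Let $u_n$ be the harmonic measure of its base, and set
\[
z_n=\gamma_{t_n}(\tau+m-m_n).
\]

The parameter $\tau+m-m_n$ lies in $[-B/\ell_n,1]$. At the level $\ell_{n_*}$ there are only finitely many domains and bases. By Proposition~\ref{prop:hairs}, $z_{n_*}$ lies in a fixed compact subset of each of these domains. So $u_{n_*}(z_{n_*})\ge c$. By Theorem~\ref{thm:key}, $u_n(z_n)\ge c$ for all $n\ge n_*$, with $c$ independent of $t$ and $\ell$.

Choose $n>n_*$ with $m_n<m\le m_{n+1}$, and let $k=m-m_n$. Then $\ell_n\asymp\ell$. The branch $L_k$ of the $n$th target sends $z_n$ to $\gamma_t(\tau)$. It sends the base to an arc $A$ that contains $\varphi(t+i\ell_n)$ and has diameter at most $C\rho(t+i\ell)$. By conformal invariance, the harmonic measure of $A$ at $\gamma_t(\tau)$ in the image of $L_k$ is at least $c$. So \eqref{eq:beurling} gives $\dist(\gamma_t(\tau),A)\le C\diam A$, and the inequality follows from \eqref{eq:koebe}. For the other disks, use the univalent map $E^j\circ L_k$.

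Since $E$ is injective on $U$, we have $\rho\le\pi$. Moreover $\rho(t+i\ell)\to0$ along any sequence $\ell\to0$ for which $\varphi(t+i\ell)$ stays bounded. Hence the spherical distance between $\gamma_t(-1/\ell)$ and $\varphi(t+i\ell)$ tends to $0$, and the accumulation sets agree. The same argument applies to each disk of the cycle.
\end{proof}

\begin{Theorem}\label{thm:main}
Suppose that $E_\kappa$ has a cycle of Siegel disks whose rotation number is of bounded type. Then $\kappa$ is the landing point of an internal ray of one of the disks, and it is the landing point of a hair. Moreover, $\infty$ is accessible from every disk of the cycle.
\end{Theorem}

\begin{proof}
We have seen that the internal ray $E(\beta_{-\theta})$ of $E(U)$ lands at $\kappa$. By Theorem~\ref{thm:follow}, so does the hair $E(\gamma_{-\theta})$. The ray $\beta_{-\theta}$ tends to $\infty$, and hence so do its iterated preimages in the cycle.
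\end{proof}

This verifies the hypotheses of the following results \cite[Corollary 3.4 and Theorem 1.4]{R07}.

\begin{Theorem}[Rempe, 2007]\label{thm:rempe}
Suppose that a hair of $E_\kappa$ lands at $\kappa$.
\begin{enumerate}
\item[(a)] If a hair lands at $\infty$, then one of its forward images lands at $\kappa$.
\item[(b)] If $\kappa$ is also accessible from a Siegel disk, then the boundary of this disk in $\Ch$ contains uncountably many indecomposable continua.
\end{enumerate}
\end{Theorem}

\begin{Theorem}\label{thm:nonlanding}
The hairs $\gamma_t$ have the following properties.
\begin{enumerate}
\item[(a)] For all $t$ outside a set of zero logarithmic capacity, $\gamma_t$ and $\beta_t$ land at a common finite point of $\partial U$.
\item[(b)] For a residual set of angles $t$, neither $\gamma_t$ nor $\beta_t$ lands. Their common accumulation set is a non-degenerate subcontinuum of $\partial U\cup\{\infty\}$ that contains $\infty$.
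\end{enumerate}
\end{Theorem}

\begin{proof}
By Beurling's theorem, a univalent map has finite radial limits outside a set of zero capacity \cite[Theorem 9.19]{Po}. So (a) follows from Theorem~\ref{thm:follow}.

The angles $t$ for which $\beta_t$ is unbounded form a $G_\delta$ set. It is dense, because it contains $-k\theta$ for every $k\ge1$. Hence, for a residual set of $t$, all the rays $\beta_{t+k\theta}$, $k\ge0$, are unbounded. For such $t$, all the hairs $\gamma_{t+k\theta}$ accumulate at $\infty$. If $\gamma_t$ landed, it would land at $\infty$. By Theorem~\ref{thm:rempe}(a), $\gamma_{t+k\theta}$ would then land at a finite point for large $k$, a contradiction. The remaining assertions follow from Theorem~\ref{thm:follow}.
\end{proof}

Finally, Jov\'e and Fagella \cite[Corollary B]{JF} proved that if $\infty$ is accessible from a Siegel disk of a transcendental entire map, then the boundary of the disk contains no periodic point. Combining this with Theorems~\ref{thm:main} and~\ref{thm:rempe}(b), we obtain the following.

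\begin{Corollary}
Suppose that $E_\kappa$ has a cycle of Siegel disks whose rotation number is of bounded type. Then the boundary of the cycle in $\Ch$ contains uncountably many indecomposable continua, and it contains no periodic point.
\end{Corollary}

\end{document}
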